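\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{mthm}{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Area}{Area}
\newcommand{\HH}{\mathbb H}
\newcommand{\e}{\mathbf e}
\newcommand{\n}{\mathbf n}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}

\begin{document}
\title[Small cuspidal eigenvalues in large genus]{The Otal--Rosas conjecture on small cuspidal eigenvalues in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Otal and Rosas conjectured that a noncompact, finite area hyperbolic surface of type $(g,n)$ has at most $2g-3$ cuspidal eigenvalues in $(0,\frac14]$. We prove this on the whole of $\mathcal M_{g,n}$, for every $n$ and all $g\ge g_0(n)$. In fact, for fixed $n$, the number of these eigenvalues falls short of $2g-3$ by an amount that tends to infinity with $g$. The proof combines two results. A surface containing one large embedded disc has many fewer than $2g-2+n$ small eigenvalues. A surface of large genus with $n$ cusps and no such disc has many residual eigenvalues.
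\end{abstract}
\maketitle

\section{Introduction}
Hyperbolic surfaces are assumed complete, connected and oriented. We write $\mathcal M_{g,n}$ for the moduli space of those of finite area with genus $g$ and $n$ cusps, and $\Delta=\dv\nabla$. An \emph{eigenvalue} is a number $\lambda$ for which $\Delta f+\lambda f=0$ has a nonzero solution in $L^2$. A solution is \emph{cuspidal} if its mean over every closed horocycle vanishes. The eigenfunctions orthogonal to the cuspidal ones are \emph{residual}. They arise from poles of Eisenstein series, and their eigenvalues lie in $[0,\frac14)$ \cite{I}.

\begin{defn}
An eigenvalue is \emph{small} if it lies in $[0,\frac14]$. For $S\in\mathcal M_{g,n}$, let $\cE$ be the complex span of the eigenfunctions with small eigenvalue, constants included, and let $N(S)=\dim\cE$. If $n\geq1$, write $N(S)=N^c(S)+N^r(S)$ for the splitting into cuspidal and residual parts.
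\end{defn}

Otal and Rosas \cite[Th\'eor\`eme 2]{O-R} proved the sharp bound
\begin{equation}\label{OR}
N(S)\le 2g-2+n .
\end{equation}
They proposed that the cusps contribute nothing to the cuspidal count.

\medskip
\noindent\textbf{Conjecture} (Otal--Rosas). \emph{If $g\ge2$, $n\ge1$ and $S\in\mathcal M_{g,n}$, then $N^c(S)\le 2g-3$.}
\medskip

Huxley \cite{Hu} and Otal \cite{O} showed that $N^c=0$ in genus $0$ and $1$. Otal also bounded the multiplicity of each small cuspidal eigenvalue by $2g-3$. Mondal \cite{M} studied the sets
$$\mathcal C_{g,n}^{1/4}(k)=\{S\in\mathcal M_{g,n}:N^c(S)<k\}.$$
He proved that they are open, and that for $k=2g-2$ and $k=2g-1$ they contain neighborhoods of particular boundary strata. The conjecture is recorded as open in \cite{B-M-P}. We prove it, for each $n$, in all but finitely many genera.

\begin{mthm}\label{T1}
For all $n\ge1$ and $k\ge0$ there is $g_0(n,k)$ such that
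$$N^c(S)\le 2g-3-k\qquad\text{for all } g\ge g_0(n,k) \text{ and all } S\in\mathcal M_{g,n}.$$
In particular $\mathcal C_{g,n}^{1/4}(2g-2)=\mathcal M_{g,n}$ for $g\ge g_0(n,0)$.
\end{mthm}

So in large genus the conjectured bound is true and is not sharp. The proof uses compactness and gives no value for $g_0$. We do not settle the conjecture for $g<g_0(n,0)$.

Let $R(S)$ be the maximum of the injectivity radius on $S$. Theorem \ref{T1} follows from the next two theorems, neither of which restricts the systole.

\begin{mthm}\label{T2}
For every $m\geq1$ there is $R_m$ such that every $S\in\mathcal M_{g,n}$, $n\ge0$, with $R(S)\ge R_m$ satisfies $N(S)\le 2g-2+n-m$.
\end{mthm}

\begin{mthm}\label{T3}
Let $n,k\ge1$ and $R>0$. If $g$ is large enough, every $S\in\mathcal M_{g,n}$ with $R(S)\le R$ satisfies $N^r(S)>k$.
\end{mthm}

\begin{proof}[Proof of Theorem \ref{T1}]
Put $m=n+k+1$. If $R(S)\ge R_m$, Theorem \ref{T2} gives $N^c\le N\le 2g-3-k$. Otherwise Theorem \ref{T3} gives $N^r\ge m$ for large $g$, and $N^c=N-N^r\le 2g-3-k$ by \eqref{OR}.
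\end{proof}

Improvements of \eqref{OR} for surfaces of large systole were obtained by Jammes \cite{Ja} and by Fortier Bourque and Petri \cite{F-P}. Theorem \ref{T2} needs a large injectivity radius at one point only. In the regime $g=O(n)$, opposite to that of Theorem \ref{T3}, Hide and Thomas \cite{H-T} bound $N$ from below, and \cite{W} bounds $N^r$ from below on random surfaces.

We sketch the proof of Theorem \ref{T2}. Like the arguments of S\'evennec \cite{Se} and of \cite{O,O-R}, it rests on a Borsuk--Ulam theorem, but it makes no use of nodal sets. On a closed surface, the $(1,0)$-forms $\omega=\partial f+h$ with $f\in\cE$ and $h$ holomorphic form a space of dimension $N-1+g$. If this exceeds $3g-3$, the dimension of the space of quadratic differentials, then for some $\omega\neq0$ a certain nonlinear $\bar\partial$-equation with right side parallel to $\bar\omega^2$ has a solution. An exact identity then bounds the Rayleigh quotient of $\omega$ below by $\frac14$. A large disc leaves room to lower by $m$ the degree of the bundle in which $\omega$ lives. This lowers the first dimension by $m$ and the second by $2m$.

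The paper is organized as follows. Section 2 collects preliminaries and Section 3 treats the $\bar\partial$-equation. Theorem \ref{T2} is proved in Section 4. Theorem \ref{T3} is proved in Section 5, independently of Sections 3 and 4.

\section{Preliminaries}
We write $\|\cdot\|_\Omega$ for the $L^2$ norm on $\Omega$, and $C,c$ for positive constants that may change from line to line.

\subsection{Cusps, collars and the core}
A \emph{cusp} will mean the region bounded by a horocycle of length $1$. A simple closed geodesic of length $\ell\le\frac12$ has a \emph{collar}
$$dt^2+\ell^2\cosh^2t\,d\theta^2,\qquad \theta\in\mathbb R/\mathbb Z,\quad \ell\cosh t<1 .$$
These regions are embedded and disjoint, and each has area at most $2$ \cite[Ch.~4]{Bu}. Their complement is the compact \emph{core} $S^\circ$, on which the injectivity radius has a universal lower bound. Each component of $\partial S^\circ$ has length $1$ and constant geodesic curvature in $(0,1]$.

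Put $\iota=\min(1,\inj)$. The following are standard consequences of the collar theorem and of area comparison.
\begin{itemize}
\item $\iota(x)\le Ce^{d(x,y)}\iota(y)$.
\item A ball of radius $\rho$ in $\HH$ centered above $x$ projects to $S$ with multiplicity at most $C_\rho/\iota(x)$.
\item The integral of $e^{-2d(\cdot,y)}$ over $S$ is at most $C$, and so is its sum over any $1$-separated set.
\end{itemize}

\begin{lem}\label{loop}
If $x\in S^\circ$, the ball $B(x,R(S)+C)$ meets $\partial S^\circ$ or contains a closed geodesic.
\end{lem}
\begin{proof}
Consider the deck transformation of a shortest essential loop at $x$. If it is hyperbolic, with translation length $\ell$ and axis at distance $t$, then $\sinh\inj(x)=\sinh(\ell/2)\cosh t$. For $\ell>\frac12$ this gives $t+\ell/2\le R(S)+C$. For $\ell\le\frac12$ it shows that the collar is within distance $R(S)+C$. If the transformation is parabolic, then $\sinh\inj(x)=e^t/2$, where $t$ is the distance to the corresponding lift of the cusp.
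\end{proof}

\begin{lem}\label{growth}
On a hyperbolic surface, possibly of infinite area, whose injectivity radius is bounded above, $\Area B(x,t)=o(e^t)$.
\end{lem}
\begin{proof}
Let $\Lambda$ be the set of endpoints of the rays from the center that stay in the Dirichlet domain of $x$. By dominated convergence, $e^{-t}\Area B(x,t)$ tends to half the visual measure of $\Lambda$. If this is positive, put a density point of $\Lambda$ at $0$ in the upper half-plane. The dilates $s\Lambda$ become dense in $\mathbb R$ as $s\to\infty$, so the convex hull of $\Lambda$ contains arbitrarily large discs. They lie in the Dirichlet domain and therefore embed, a contradiction.
\end{proof}

\subsection{Line bundles}
Let $\Sigma$ be an oriented Riemannian surface with Gauss curvature $K$. We regard its tangent bundle $T$ as a complex line bundle. For a Hermitian line bundle $\cL$ with a unitary connection, define $D:\Gamma(\cL)\to\Gamma(\cL\otimes T)$ by
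$$D\phi=(\nabla_{\xi}\phi+i\nabla_{i\xi}\phi)\otimes\xi,\qquad \xi \text{ any unit tangent vector}.$$
This is a multiple of $\bar\partial$. If $\Sigma$ is closed of genus $g$, then $D$ has index $\deg\cL+1-g$, and it is injective when $\deg\cL<0$. For $\cL=T^{-1}$ we have $DD^*=-\Delta$ on functions.

Where $\phi\ne0$, write $\nabla\phi=(d\log|\phi|+i\vartheta)\phi$ and let $B_\phi$ be the vector field $i\vartheta^\sharp$. Then
\begin{equation}\label{rules}
D\phi/\phi=\nabla\log|\phi|+B_\phi,\qquad B_{\phi\otimes\phi'}=B_\phi+B_{\phi'},\qquad \dv B_\phi=j .
\end{equation}
Here $j$ is the curvature of $\cL$, normalized so that $\int j=2\pi\deg\cL$. For $T$ it equals $K$. A unit vector field $\e$ satisfies $\dv\e=-B_\e\cdot\e$.

\section{An inequality for the Cauchy--Riemann operator}
Throughout this section we assume
\begin{equation}\label{curv}
2j+K\ge1,\qquad\text{and we put}\quad V=\tfrac14-2(j-1)_+ .
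\end{equation}
The basic example is $\cL=T^{-1}$ on a hyperbolic surface, where $j=1$ and $V=\frac14$.

\subsection{Companions}
\begin{defn}
Let $\omega$ be a smooth section of $\cL$ and $r=|\omega|$. A \emph{companion} of $\omega$ is a section $X$ of $\cL^{-2}\otimes T^{-1}$ with $|X|\le1$ and $|DX|\le1$ such that
\begin{equation}\label{comp}
DX=-(1-v^2)(\omega/r)^{-2}\ \text{ on }\{r>0\},\qquad\text{where } v=1-\sqrt{1-|X|}.
\end{equation}
\end{defn}

Derivatives are meant in the sense of distributions. By elliptic regularity, $X\in W^{1,p}_{\rm loc}$ for all $p<\infty$, and $X$ is smooth on $U=\{r>0,\ 0<v<1\}$. Near a zero of $X$ in $\{r>0\}$, both $X$ and $v^2$ are $C^2$. Such zeros form a null set, because $DX\neq0$ there.

\begin{prop}\label{exist}
Let $\Sigma$ be closed of genus $g$. Every complex space $\mathcal W$ of smooth sections of $\cL$ with $2\deg\cL+1-g<\dim\mathcal W<\infty$ contains a nonzero section that has a companion.
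\end{prop}
\begin{proof}
By \eqref{curv}, $\cL^{-2}\otimes T^{-1}$ has negative degree. On this bundle $D$ is injective, with cokernel of dimension $2\deg\cL+1-g$. Let $\Pi$ be the orthogonal projection onto the cokernel, and let $G$ be the compact operator on $L^2$ with $DG=1-\Pi$. Choose finite rank orthogonal projections $\Pi_k\to1$ on $L^2(\cL^{-2}\otimes T^{-1})$. Set $v=1$ where $|X|>1$, and define
$$\mathcal F_k(\omega,X)=-(1-v^2)\frac{r^2}{r^2+1/k}(\omega/r)^{-2}.$$
The map $(\omega,X)\mapsto(\Pi\mathcal F_k,\ X-\Pi_kG\mathcal F_k)$ is continuous on $\mathcal W\oplus\operatorname{im}\Pi_k$. It commutes with multiplication by $e^{2\pi i/3}$, and its target has smaller complex dimension than its source. By the Borsuk--Ulam theorem for $\mathbb Z/3$ \cite{Do}, such a map has a zero on the unit sphere of any norm. Take the norm $\max(\|\omega\|,\|X\|/C)$ with $C>\|G\|\Area(\Sigma)^{1/2}$. Since $|\mathcal F_k|\le1$, the zero $(\omega_k,X_k)$ has $\|\omega_k\|=1$.

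Along a subsequence, $\omega_k\to\omega\neq0$, $\mathcal F_k\rightharpoonup\mathcal F$, and $X_k\to X=G\mathcal F$ in $L^2$ and almost everywhere. Then $DX=\mathcal F$, equation \eqref{comp} holds, and $|DX|\le1-v^2$. On $\{|X|>1\}$ we have $DX=0$, so $\Delta\log|X|=2j+K>0$. This set is therefore empty.
\end{proof}

\subsection{A sum of squares}
Let $X$ be a companion of $\omega$. Where $r>0$ and $X\neq0$, define the vector fields
$$u=-\nabla\log r,\qquad B=B_\omega,\qquad P=-B_X,\qquad \e=(\omega/r)^{-2}(X/|X|)^{-1}.$$
By \eqref{rules} and \eqref{comp},
\begin{equation}\label{struct}
\begin{gathered}
|D\omega|=r|B-u|,\qquad \dv B=j,\qquad \dv P=2j+K,\\
\dv\e=(2B-P)\cdot\e,\qquad \nabla|X|=|X|P-(1-v^2)\e .
\end{gathered}
\end{equation}
On $U$ put $a=\nabla v$, $\kappa=\frac{2v}{(1-v)(2-v)}$ and
\begin{multline}\label{Theta}
\Theta=\bigl|u-B-2v(a-vB)\bigr|^2+(1-v^2)\Bigl|2(a-vB)+\frac{\e}{2(1-v)}\Bigr|^2\\
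+\kappa\bigl|a+(v-\tfrac12)\e\bigr|^2 .
\end{multline}
Put $\Theta=0$ off $U$.

\begin{prop}\label{ineq}
If $\Sigma$ is closed and $X$ is a companion of $\omega$, then
$$\int|D\omega|^2-V|\omega|^2\ \ge\ \int r^2\Theta .$$
\end{prop}
\begin{proof}
As in the usual proof of Hardy's inequality, we add a divergence. Since $|X|=v(2-v)$, the last equation of \eqref{struct} gives, on $U$,
\begin{equation}\label{P}
P=\frac{1-v}{v(2-v)}\bigl(2a+(1+v)\e\bigr).
\end{equation}
Equivalently, $\nabla v^2=\alpha P-\gamma\e$ with $\alpha=\frac{v^2(2-v)}{1-v}$ and $\gamma=v(1+v)$. Take the divergence and substitute \eqref{P}:
\begin{align*}
\Delta v^2&=\alpha(2j+K)+\alpha' a\cdot P-\gamma' a\cdot\e-\gamma(2B-P)\cdot\e\\
&=\alpha(2j+K-1)+4|a|^2+2(1+v)(a-vB)\cdot\e\\
&\qquad+\kappa|a+(v-\tfrac12)\e|^2+2v^2+\frac1{2(1-v)} .
\end{align*}
Let $Y=\nabla v^2-2v^2B=2v(a-vB)$. We have
\begin{align*}
\dv Y&=\Delta v^2-4v\,a\cdot B-2v^2j,\\
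|B-u|^2-2u\cdot Y&=|u-B-Y|^2-2B\cdot Y-|Y|^2 .
\end{align*}
Adding these gives the identity
$$|B-u|^2-\tfrac14+r^{-2}\dv(r^2Y)=\Theta+\alpha(2j+K-1)-2v^2(j-1).$$
Hence, by \eqref{curv},
\begin{equation}\label{ptw}
|B-u|^2-V+r^{-2}\dv(r^2Y)\ge\Theta\qquad\text{on }U.
\end{equation}

It remains to justify integrating this. Inequality \eqref{ptw} holds for any Lipschitz amplitude $r$, with $B$ and $X$ unchanged. So we may replace $r$ by $(r-\delta)_+$ and let $\delta\to0$ at the end, using Fatou's lemma. Thus we may assume that $r$ has compact support in $\{\omega\neq0\}$. There $Y$ is $C^1$ near the zeros of $X$, and only the set $\{v=1\}$ needs attention.

Let $\eta>0$ be small and $v_1=1-\eta$. On $\{v>v_1\}$ replace $Y$ by
$$\tilde\alpha P-\gamma(v_1)\e-2v_1^2B,\qquad \tilde\alpha=\alpha(v_1)+\eta^{-2}\log\frac{|X|}{1-\eta^2}.$$
The coefficients of $P$, $\e$ and $B$ are now Lipschitz functions of $|X|$. So $\dv(r^2Y)$ is integrable, is given by the product rule, and has integral zero.

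On $\{v>v_1\}$ we have $\alpha(v_1)\le\tilde\alpha\le C/\eta$ and $\nabla\tilde\alpha=\eta^{-2}(P+O(\eta))$. The term $\eta^{-2}|P|^2$ absorbs all other terms containing $P$. Hence the left side of \eqref{ptw} is at least $\alpha(v_1)-C(1+|u|^2+|B|^2)$ on this set, with $C$ independent of $\eta$. Therefore
$$\int|D\omega|^2-Vr^2\ge\int_{v\le v_1}r^2\Theta-\int r^2\bigl(C(1+|u|^2+|B|^2)-\alpha(v_1)\bigr)_+ .$$
As $\eta\to0$ we have $\alpha(v_1)\to\infty$, and the last integral tends to $0$ by dominated convergence.
\end{proof}

\subsection{Compactness and the case of equality}
\begin{lem}\label{cpt}
Let $\omega_i\to\omega$ in $C^1_{\rm loc}$ on an open set, with $\omega$ smooth, and let $X_i$ be companions of $\omega_i$. A subsequence of $(X_i)$ converges locally uniformly to a companion of $\omega$, and $\int r^2\Theta\le\liminf\int r_i^2\Theta_i$ along it.
\end{lem}
\begin{proof}
The $X_i$ are bounded in $W^{1,p}_{\rm loc}$. On compact subsets of the limiting set $U$, the $a_i$ converge weakly and the other quantities in \eqref{Theta} converge uniformly. Since $\Theta$ is convex in $a$, the lemma follows.
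\end{proof}

Where $r>0$, put $w=r^{-2}$ and $b=\log w$.

\begin{lem}\label{rigid}
Let $\omega\not\equiv0$ be a smooth section of $T^{-1}$ over $\HH$, with a companion for which $\Theta=0$. Then, everywhere on $\HH$,
$$r>0,\qquad v=\tfrac12,\qquad \nabla b=\e,\qquad \nabla^2w=w\,\mathrm{Id}.$$
\end{lem}
\begin{proof}
If $U$ were empty, $v$ would equal $0$ or $1$ on some ball in $\{r>0\}$. The first value contradicts \eqref{comp}. The second gives $P=0$, whereas $\dv P=1$. So $U\neq\emptyset$. On $U$, the equation $\Theta=0$ and \eqref{P} give
\begin{equation}\label{tight}
\begin{gathered}
a=(\tfrac12-v)\e,\qquad P=\frac{1-v}{v}\,\e,\\
B-u=\frac{v}{2(1-v)}\,\e,\qquad u=\frac{3-6v+2v^2}{4v(1-v)}\,\e .
\end{gathered}
\end{equation}
Suppose $v\ne\frac12$ at a point of $U$, and follow the integral curve of $\e$ backwards from there. Along it $\dot v=\frac12-v$, and $r^2$ is a constant multiple of $(1-v)|2v-1|v^{-3}$. The curve stays in $U$ until $v$ reaches $0$ or $1$, which takes finite time. In the first case $r\to\infty$. In the second, $r$ vanishes like the square root of the remaining time. Both are impossible, because $r$ is locally Lipschitz.

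So $v=\frac12$ and $\nabla b=\e=B$ on $U$. It follows that $U$ has no boundary, so $U=\HH$. From $|\nabla b|=1$ and $\Delta b=\dv B=1$ we get $\nabla^2b=\mathrm{Id}-db\otimes db$, which is the last assertion.
\end{proof}

\section{Proof of Theorem \ref{T2}}
Fix $m$. We argue by contradiction and consider a sequence of surfaces $S$ with
$$N(S)>2g-2+n-m\qquad\text{and}\qquad R=R(S)\to\infty.$$
Let $p\in S$ be a point with $\inj(p)=R$. We omit the index of the sequence. Constants may depend on $m$ but are uniform along the sequence. Put $A=\Delta+\frac14$, so that $0\le A\le\frac14$ on $\cE$.

\subsection{Lowering the degree}
Put $\cD_l=B(p,\rho_0+l)$, where $\rho_0=\rho_0(m)$ is chosen in the next proof.

\begin{prop}\label{data}
There are $f\in\cE$ with $\|f\|_{\cD_3}=1$ and, over $S\setminus\overline{\cD_1}$, a smooth section $\omega$ of $T^{-1}$ with a companion, such that $D\omega=f$ and, with $h=\omega-4D^*f$,
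\begin{equation}\label{budget}
\int r^2\Theta+\|h\|^2+\|Af\|^2\le C .
\end{equation}
\end{prop}
\begin{proof}
We construct a closed surface $\Sigma$ of genus $g$ and a function $j\le\frac{17}{16}$ satisfying \eqref{curv}. Outside the regions modified below, $\Sigma$ coincides with $S$ and $j=1$.

Let $\varphi$ be a radial cut-off supported in $\cD_{-1}$, equal to $1$ on $\cD_{-2}$, with $|\Delta\varphi|$ universally bounded. Multiply the metric by $e^{-2s\varphi}$. There is a universal $s_0>0$ such that $K\ge-\frac98$ for $0\le s\le s_0$. If $\rho_0$ is large, some such $s$ lowers the area by exactly $4\pi m$. Put $j=(1-K)/2$ on $\cD_0$. By Gauss--Bonnet, $\int_{\cD_0}(j+K)=-2\pi m$.

Write each cusp as $dt^2+\ell(t)^2d\theta^2$ with $\ell=e^{-t}$, and let $t_0$ be large. Change $\ell$ for $t>t_0+5$, keeping $\ell''\le\ell$, so that the surface closes up smoothly. The cap $\{t\ge t_0\}$ has $K\ge-1$ and area between $(1-e^{-5})e^{-t_0}$ and $e^{-t_0}$. Choose $j\in[1,\frac{17}{16}]$ on it, equal to $1$ near the boundary, with integral $e^{-t_0}$. Then $j+K$ has integral $2\pi$ over the cap.

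Thus $j+K$ is supported in disjoint discs, and its integral over each lies in $2\pi\mathbb Z$. It is therefore the curvature of a line bundle $L$ which is trivial, with the trivial connection, outside these discs. The bundle $\cL=T^{-1}\otimes L$ has curvature $j$, satisfies $V\ge\frac18$, and has degree
$$\deg\cL=2g-2+n-m<N(S).$$

Let $\chi$ be a cut-off with bounded gradient that vanishes near $\overline{\cD_0}$ and the caps, and equals $1$ outside $\cD_1$ and the sets $\{t>t_0-1\}$. Regard $\chi\cE$ as a space of sections of $L$. By analyticity it has dimension $N(S)$. The space $\{\omega\in\Gamma(\cL):D\omega\in\chi\cE\}$ has dimension at least
$$N(S)+\deg\cL+1-g>2\deg\cL+1-g.$$
By Proposition \ref{exist} it contains some $\omega\ne0$ with a companion. Write $D\omega=\chi f$ and $h=\omega-4D^*(\chi f)$. Since $V=\frac14$ on the support of $\chi$, expanding $\int V|h|^2$ gives
$$\int|D\omega|^2-V|\omega|^2+V|h|^2=4\|\nabla(\chi f)\|^2-\|\chi f\|^2 .$$
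Moreover, using $\langle Af,f\rangle\ge4\|Af\|^2$,
\begin{align*}
\|\nabla(\chi f)\|^2-\tfrac14\|\chi f\|^2&=\int|\nabla\chi|^2|f|^2-\operatorname{Re}\langle Af,\chi^2f\rangle\\
&\le-3\|Af\|^2+C\|f\|^2_{\{\chi<1\}} .
\end{align*}
Proposition \ref{ineq} now bounds the left side of \eqref{budget} by $C\|f\|_{\{\chi<1\}}^2$. In particular $f\ne0$, since otherwise $\omega=h=0$. Normalize so that $\|f\|_{\cD_3}=1$.

Finally let $t_0\to\infty$, with $S$ fixed. As $\|\cdot\|_{\cD_3}$ is a norm on the finite dimensional space $\cE$, the functions $f$ subconverge and $\limsup\|f\|_{\{\chi<1\}}\le1$. The sections $\omega$ are bounded in $L^2$, so they subconverge smoothly on $S\setminus\overline{\cD_1}$. Lemma \ref{cpt} completes the proof.
\end{proof}

We shall show that \eqref{budget} is incompatible with $R\to\infty$. Note that
\begin{equation}\label{ell}
Dh=4Af,\qquad D^*D\omega=\tfrac14(\omega-h).
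\end{equation}

\subsection{Regular points}
Extend $r^2\Theta$ and $h$ by zero to $\cD_1$. Define a measure and a function on $S$ by
\begin{gather*}
\nu=\delta_p+\Bigl(r^2\Theta+|h|^2+\sum_{l=1}^3|A^lf|^2\Bigr)d\!\Area,\\
\nu_x=\frac1{\iota(x)}\int e^{-2d(x,y)}d\nu(y).
\end{gather*}
Then $\nu(S)\le C$ and $\nu_y\le Ce^{3d(x,y)}\nu_x$. The lift of $\nu$ to $\HH$ has mass at most $C_\rho\nu_x$ on a ball of radius $\rho$ centered above $x$. By \eqref{ell}, this mass controls $h$ locally in $H^5$, away from $\overline{\cD_1}$.

\begin{lem}\label{reg}
\textup{(i)} $r(x)^2\le Ce^{3d(x,p)}$ on $S\setminus\cD_2$.

\textup{(ii)} For each $\epsilon\in(0,1)$ there is $\Lambda$ with the following property. If $x\notin\cD_2$ and $r(x)^2>\Lambda\nu_x$, then $x\notin\cD_{10}$, and on $B(x,5)$
\begin{equation}\label{good}
r>0,\qquad|v-\tfrac12|\le\epsilon,\qquad|\nabla b-\e|\le\epsilon,\qquad|\nabla^2w-w\,\mathrm{Id}|\le\epsilon w .
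\end{equation}
\end{lem}
\begin{proof}
First consider any sequence of points $y$ such that
\begin{equation}\label{blow}
d(y,p)\to\infty,\quad r(y)^2/\nu_y\to\infty,\quad r^2\le r(y)^2e^{3d(y,\cdot)}\text{ off }\cD_2 .
\end{equation}
Lift $\omega/r(y)$ to $\HH$, with $y$ at the origin. By \eqref{ell} and Lemma \ref{cpt}, the lifts subconverge in $C^2_{\rm loc}$, together with their companions in $C^0_{\rm loc}$, to a pair as in Lemma \ref{rigid}. So \eqref{good} eventually holds on $B(y,5)$. In particular $|\nabla\log r^2|(y)<3$.

On each surface $\omega\in L^2$, so $\iota r^2$ is bounded off $\cD_2$ by elliptic estimates. The maxima used below therefore exist.

(i) Let $y$ maximize $r^2e^{-3d(p,\cdot)}$ on $S\setminus\cD_2$, and suppose that the maximum $\mu$ tends to infinity. If $d(y,p)\to\infty$, then \eqref{blow} holds, and $|\nabla\log r^2|(y)<3$ contradicts maximality. So we may assume that $d(y,p)$ is bounded. By \eqref{budget} and $\|f\|_{\cD_3}=1$, the sections $\omega$ are locally bounded in $\cD_3\setminus\overline{\cD_1}$. Hence $\mu^{-1/2}\omega$ subconverges on $\HH\setminus\overline{\cD_1}$ to a nonzero solution of $D^*D\omega=\frac14\omega$ that vanishes on an open set. This contradicts analyticity.

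(ii) Suppose $r(x)^2/\nu_x\to\infty$, and let $y$ maximize $r^2e^{-3d(x,\cdot)}$ on $S\setminus\cD_2$. Then $r(y)^2/\nu_y\to\infty$. Since $\nu_y\ge e^{-2d(y,p)}$, part (i) gives $d(y,p)\to\infty$. So \eqref{blow} holds, and maximality forces $y=x$ eventually. This proves (ii).
\end{proof}

Fix a sufficiently small absolute constant $\epsilon$. Call $x\notin\cD_2$ \emph{regular} if $r(x)^2>\Lambda\nu_x$. Let $I$ be the compact set of points of $S^\circ\setminus\cD_2$ that are not regular. It contains $\partial\cD_2$, and $\int_Ir^2\le C\nu(S)\le C$.

Choose $\phi\in C_c^\infty(0,1)$ with $\phi(v)=v^2/(1-v)^2$ on $[\frac14,\frac34]$. The vector field $Z=r^2\phi(v)\e$ lies in $W^{1,p}_{\rm loc}$, and
$$\dv Z=r^2\bigl(\phi(v)(2B-2u-P)+\phi'(v)a\bigr)\cdot\e .$$
For $v\in\operatorname{supp}\phi$, the relations \eqref{tight} hold up to errors $O(\sqrt\Theta)$. At regular points the main terms cancel, because
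$$\frac{v}{1-v}-\frac{1-v}{v}+\frac{1-2v}{v(1-v)}=0 .$$
So $|\dv Z|\le Cr^2\sqrt\Theta$ there. At all points, $|\dv Z|+|Z||\nabla b|\le Cr^2(1+\Theta)$. Consequently, for every measurable $\Omega\subset S^\circ\setminus\cD_2$,
\begin{equation}\label{flux}
\int_\Omega|\dv Z|\le C+C\|\omega\|_\Omega,\qquad\text{and}\qquad\int_I|Z||\nabla b|\le C .
\end{equation}

\subsection{The contribution of cusps and collars}
\begin{lem}\label{neck}
The quantity $F=\int_{\partial S^\circ}r^2$ satisfies $F\le Ce^{0.85R}$.
\end{lem}
\begin{proof}
Put $M=\int_{S^\circ\setminus\cD_2}r^2$. It suffices to prove
\begin{equation}\label{two}
F\le C+C\sqrt M,\qquad M\le Ce^{1.7R}+Ce^{\epsilon R}F .
\end{equation}

The components of $\partial S^\circ$ contained in $I$ contribute at most $C\nu(S)$ to $F$. On any other component \eqref{good} holds. Let $k\le1$ be its curvature and $\n$ its unit normal into $S^\circ$. Along the curve, the second derivative of $w$ is at least $(1-\epsilon)w-k\,\partial_\n w$. Integrating gives $\int w\,\partial_\n b\ge(1-\epsilon)\int w$. Now $\partial_\n b\le1+\epsilon$, and both $b$ and $\partial_\n b$ are uniformly Lipschitz. So $\partial_\n b\ge\frac34$ on the whole curve if $\epsilon$ is small, and then $Z\cdot\n\ge r^2/2$. The divergence theorem and \eqref{flux} give the first inequality of \eqref{two}.

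Let $x\in S^\circ$ be regular. The function $w$ is strictly convex at regular points, so no closed geodesic consists of regular points. By Lemma \ref{loop}, a nearest point $x'$ of $I\cup\partial S^\circ$ is within distance $R+C$ of $x$. The open segment from $x'$ to $x$ consists of regular points.

\emph{Case 1: $x'\notin I$.} The segment leaves $\partial S^\circ$ orthogonally, with $w'(0)>0$ and $w''\ge(1-\epsilon)w$. So $r^2\le2r(x')^2e^{-(1-\epsilon)t}$ at time $t$. The normal exponential map has Jacobian at most $e^t$. These points therefore contribute at most $Ce^{\epsilon R}F$ to $M$.

\emph{Case 2: $x'\in I$.} Fix a maximal $1$-separated subset of $I$, and assign $x$ to a point $z$ of it with $d(z,x')\le1$. Since $\sum_zr(z)^2\le C$, it suffices to show that the points assigned to $z$ contribute at most $Ce^{1.7R}r(z)^2$.

Lift to $\HH$, using one fixed lift of $z$. The geodesic $[z,x]$ has length at most $R+C$ and stays within distance $1$ of $[x',x]$. So \eqref{good} holds within distance $3$ of it. The points with $r(x)^2\le e^{R/2}r(z)^2$ contribute at most $Ce^{1.5R}r(z)^2$.

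For the remaining points, $|b'|\le1+\epsilon$ shows that $w$ attains its minimum on $[z,x]$ after time $0.45R$. Since $w''\ge(1-\epsilon)w$, it follows that $b'\le-1+\epsilon$ on $[0,0.4R]$ when $R$ is large. During that time the velocity of $[z,x]$ is $-\nabla b+O(\sqrt\epsilon)$.

Suppose that two such geodesics were at distance exactly $1$ at a time $t\le0.4R$. As $\nabla^2b\ge-C\epsilon$, their distance would be increasing at rate at most $C\sqrt\epsilon$. But for two geodesics from one point of $\HH$ this rate is $2\tanh(\frac12)\coth t$, which is larger. Hence all these geodesics lie in a sector of angle $Ce^{-0.4R}$. Their endpoints cover area at most $Ce^{0.6R}$ and satisfy $r^2\le Ce^{(1+\epsilon)R}r(z)^2$. This gives the required bound.
\end{proof}

\subsection{End of the proof}
The pointed surfaces $(S,p)$ converge to $\HH$. By Lemma \ref{reg}(i) and elliptic estimates, we may assume that $f\to f_\infty$ on $\HH$ and $\omega\to\omega_\infty$ off $\overline{\cD_1}$, locally uniformly. We may also assume that $\nu$ converges vaguely to a finite measure $\nu_\infty$. Note that $\|f_\infty\|_{\cD_3}=1$.

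\emph{Step 1: $\omega_\infty$ tends to zero at infinity.} Given $x\in S^\circ\setminus\cD_2$, let $y$ maximize $r^2e^{-0.9d(x,\cdot)}$ on this compact set. Since $|\nabla b|>0.9$ at regular points, either $y\in I$ or $y$ is a regular point of $\partial S^\circ$. In the second case $r(y)^2\le CF$ and $d(p,y)\ge R-1$. By Lemma \ref{neck},
\begin{equation}\label{decay}
r(x)^2\le C\int e^{-0.9d(x,z)}d\nu(z)+Ce^{-0.05R+d(x,p)} .
\end{equation}
In the limit, $|\omega_\infty(x)|^2\le C\int e^{-0.9d(x,z)}d\nu_\infty(z)$, which tends to $0$ as $x\to\infty$.

\emph{Step 2: $\|f_\infty\|^2_{B(p,k)}\le Ck^2$.} Fix a large integer $k$. By Step 1 there is $\rho\ge k$ such that, far enough along the sequence, $r^2<e^{-k}$ on $\partial B(p,\rho)$. For integers $l\le k$, let $M_l$ be the integral of $r^2$ over $\{b<l\}\cap B(p,\rho)\setminus\cD_2$. By \eqref{decay}, $M_l=0$ for $l\le-C$.

Integrate the divergence of $\min(1,(l-b)_+)Z$ over $B(p,\rho)\setminus\cD_2$. At regular points $Z\cdot\nabla b\ge r^2/2$, so \eqref{flux} gives
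$$M_l-M_{l-1}\le C+C\sqrt{M_l}.$$
The constants do not depend on $k$, so $M_k\le Ck^2$. The part of $B(p,k)$ where $r^2\le e^{-k}$ adds only a bounded amount. Hence $\|\omega_\infty\|^2_{B(p,k)\setminus\cD_2}\le Ck^2$. Step 2 follows from $f=D\omega$ and the interior estimate for \eqref{ell}.

\emph{Step 3: the contradiction.} By \eqref{budget}, $\|\Delta^lAf\|\le C4^{-l}$ for all $l\geq0$, and the same holds for $f_\infty$. So $Af_\infty\in L^2(\HH)$ has spectral measure supported in $[0,\frac14]$. The spectrum of $-\Delta$ on $\HH$ is absolutely continuous and equals $[\frac14,\infty)$. Therefore $Af_\infty=0$.

Since $f_\infty\ne0$, one of its Fourier coefficients in polar coordinates $(t,\theta)$ is a nonzero multiple of the regular radial solution
$$\int_0^{2\pi}\frac{\cos l\theta\,d\theta}{(\cosh t-\sinh t\cos\theta)^{1/2}}\ \sim\ 4te^{-t/2}\qquad(t\to\infty).$$
This gives $\|f_\infty\|^2_{B(p,k)}\ge ck^3$ for large $k$, contradicting Step 2. Theorem \ref{T2} is proved.\qed

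\section{Proof of Theorem \ref{T3}}
Suppose that $S_i\in\mathcal M_{g_i,n}$, $g_i\to\infty$, $R(S_i)\le R$ and $N^r(S_i)\le k$. We take limits of rescaled solutions on degenerating surfaces, a device used in \cite{Wo,Ji,M}. Here the limit surfaces may a priori have infinite area.

\subsection{Decay of the resolvent}
On $S=S_i$, let $\tau$ be the signed distance to the boundary of the union of the cusps, negative inside the cusps. From every point there is a \emph{descending ray}, that is, a geodesic ray along which $\tau$ decreases at unit speed. Flowing for time $t$ away from the cusps along these rays multiplies area by $e^t$.

Let $\psi\ge0$ be a fixed nonzero smooth function of $\tau$, supported in $\{-1\le\tau\le0\}$. It is orthogonal to all cuspidal eigenfunctions. List the residual eigenvalues as $\lambda_1,\dots,\lambda_k$, adding zeros if there are fewer than $k$. For $|\sigma-\frac12|\le\frac14$ put
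$$\lambda=\tfrac14-\sigma^2,\qquad q(\sigma)=\prod_l(\lambda_l-\lambda),\qquad G_\sigma=q(\sigma)(-\Delta-\lambda)^{-1}\psi .$$
For real $\sigma>\frac12$, both $q(\sigma)$ and $G_\sigma$ are positive.

\begin{lem}\label{wave}
$G_\sigma$ is holomorphic in $\sigma$, and for all real $t$
$$\|e^{\sigma t}G_\sigma\|_{\{\tau\ge t\}}\le C(n,k).$$
\end{lem}
\begin{proof}
The function $\tilde\psi=\prod_l(\lambda_l+\Delta)\psi$ has bounded norm and is supported in $\{\tau\le0\}$. Its spectral measure is carried by $[\frac14,\infty)$. As in \cite{L-P}, we write the resolvent through the wave equation:
$$(-\Delta-\lambda)^{-1}\tilde\psi=\frac1\sigma\int_0^\infty e^{-\sigma s}\cos\Bigl(s\sqrt{-\Delta-\tfrac14}\Bigr)\tilde\psi\,ds .$$
At time $s$ the wave has norm at most $\|\tilde\psi\|$ and is supported in $\{\tau\le s\}$. So this function has the stated properties. It differs from $G_\sigma$ by a polynomial in $\lambda$ and $\Delta$, with bounded coefficients, applied to $\psi$.
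\end{proof}

\subsection{Limit surfaces}
All limits and bounds below are taken along a fixed nonprincipal ultrafilter. A \emph{site} is a class of sequences $x_i\in S_i^\circ$, two sequences being equivalent if their distance is bounded. A site determines a pointed limit $(Y,x)$ of $(S_i,x_i)$, which is a hyperbolic surface with injectivity radius at most $R$. We denote the site by $Y$ as well. On $Y$ put
$$\beta=\lim\bigl(\tau-\tau(x_i)\bigr),\qquad G^Y_\sigma=\lim e^{\sigma\tau(x_i)}G_\sigma .$$
By Lemma \ref{wave} and elliptic estimates, the second limit exists locally smoothly, is holomorphic in $|\sigma-\frac12|<\frac14$, and satisfies
\begin{equation}\label{tail}
\|e^{\sigma t}G^Y_\sigma\|_{\{\beta\ge t\}}\le C\qquad(t\in\mathbb R).
\end{equation}
If $G^Y\not\equiv0$, let $o(Y)\geq0$ be its order of vanishing at $\sigma=\frac12$, and let $H_Y$ be the leading Taylor coefficient. The order does not depend on the representative $(x_i)$. Call a site \emph{early} if $\Area\{\tau\le\tau(x_i)\}$ is bounded.

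\begin{lem}\label{const}
If $Y$ is early and $G^Y\not\equiv0$, then $H_Y$ is a positive constant and $Y$ has finite area.
\end{lem}
\begin{proof}
Divide by $(\sigma-\frac12)^{o(Y)}$ and let $\sigma\downarrow\frac12$. We find that $H=H_Y$ is nonnegative and superharmonic. It is harmonic outside a compact set, namely the limit, possibly empty, of the support of $\psi$. Cauchy's estimate applied to \eqref{tail} gives
\begin{equation}\label{Htail}
\|H\|_{\{\beta\ge t\}}\le Ce^{-t/2}.
\end{equation}

Since $Y$ is early, each set $\{\beta\le t\}$ has finite area. We claim that $Y_t=\{t\le\beta\le t+1\}$ has area $o(e^t)$. Given $\eta>0$, choose $\rho$ so that $\{\beta\le2\}\setminus B(x,\rho)$ has area less than $\eta$. From a point of $Y_t$, follow a limit of descending rays for time $t$. If we arrive in $B(x,\rho+1)$, the starting point lies in $B(x,\rho+t+1)$, which has area $o(e^t)$ by Lemma \ref{growth}. The other starting points have total area at most $\eta e^t$, by the Jacobian of the flow on $S_i$ and passage to the limit on compact sets. This proves the claim.

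By \eqref{Htail} and Cauchy--Schwarz, $\int_{Y_t}H\to0$. For $c>0$, the function $H_c=\min(H,c)$ is superharmonic. Outside a compact set, $|\nabla H_c|\le CH_c$ by the gradient estimate for positive harmonic functions. Test the nonnegative measure $-\Delta H_c$ against $\min(1,(t+1-\beta)_+)$. This is legitimate, since the support has finite area and $\nabla H_c$ is bounded. For large $t$ we find that the mass of $-\Delta H_c$ on $\{\beta\le t\}$ is at most $C\int_{Y_t}H$.

So $H_c$ is harmonic for every $c$, which forces $H$ to be constant. Then $Y$ has finite area by \eqref{Htail}.
\end{proof}

Say that $Y'$ \emph{follows} $Y$ if these sites have representatives $x_i'$ and $x_i$ on opposite boundaries of a collar $\{|t|<\rho_i\}$, where $\rho_i\to\infty$ and $\tau(x_i')-\tau(x_i)\ge2\rho_i$.

\begin{lem}\label{drop}
Let $Y$ and $Y'$ be early, let $Y'$ follow $Y$, and suppose $G^Y\not\equiv0$. Then $G^{Y'}\not\equiv0$ and $o(Y')<o(Y)$.
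\end{lem}
\begin{proof}
Let $\sigma\in(\frac12,\frac34)$, and let $x_i'$ lie on $\{t=\rho_i\}$. Let $\Phi(t)$ be $(\ell\cosh t)^{1/2}$ times the mean of $G_\sigma$ over the circle with coordinate $t$. Then $\Phi>0$ and
$$\Phi''=\Bigl(\sigma^2+\frac1{4\cosh^2t}\Bigr)\Phi .$$
Let $y$ solve this equation with $y(\rho_i)=0$ and $y'(\rho_i)=-1$. Since $\cosh^{-2}t$ is integrable, $ce^{\sigma s}\le y(\rho_i-s)\le Ce^{\sigma s}$ for $s\ge1$. The Wronskian $\Phi'y-\Phi y'=\Phi(\rho_i)$ is positive, so $\Phi/y$ is increasing. Hence
$$\Phi(\rho_i-s)\ge c\,e^{\sigma s}e^{-2\sigma\rho_i}\Phi(-\rho_i)\qquad(1\le s\le2\rho_i).$$
Pass to the limit. The mean of $G^{Y'}_\sigma$ over a horocycle of length $e^{-s}$ is at least $c\,e^{(\sigma+1/2)s}$ times the mean of $G^Y_\sigma$ over a horocycle of length $1$. In particular $G^{Y'}\not\equiv0$.

Suppose $o(Y')\ge o(Y)$. Divide by $(\sigma-\frac12)^{o(Y)}$ and let $\sigma\downarrow\frac12$. By Lemma \ref{const}, the first mean tends to a number independent of $s$. Its lower bound tends to $c\,e^sH_Y$, which is impossible for large $s$.
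\end{proof}

\subsection{End of the proof}
The boundaries of the $n$ cusps define at most $n$ early sites, which we call \emph{roots}. At a root, $(-\Delta-\lambda)G^Y_\sigma=q(\sigma)\psi$ with $\psi\not\equiv0$. So $G^Y\not\equiv0$ and $o(Y)\le k$.

Let $(x_i)$ represent an early site, and take a descending ray from $x_i$. Points of this ray in $S_i^\circ$ at mutual distance at least $1$ have disjoint neighborhoods of definite area in $\{\tau\le\tau(x_i)+1\}$. There are thus boundedly many of them, and the ray meets finitely many sites. These sites are early, and the last one is a root. Between two consecutive sites the ray spends an unbounded time in one collar. Being minimizing, it crosses that collar.

So every early site is reached from a root by a chain of early sites, each following the previous one. By Lemma \ref{drop}, the chain has at most $k$ steps. By Lemma \ref{const}, each of its members has finite area, hence finitely many cusps, hence finitely many followers. We conclude that there are finitely many early sites $(Y^l,x^l)$, all of finite area.

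Choose $\rho$ so large that, for each $l$, all points of $Y^l$ that are limits of core points lie in $B(x^l,\rho-1)$. Let $\Omega_i\subset S_i$ be the union of the open balls $B(x^l_i,\rho)$, the collars meeting them, and the cusps. Its area is bounded. Since $g_i\to\infty$, the core $S_i^\circ$ is not contained in these balls. Let $y_i$ minimize $\tau$ on the rest of the core.

Then $\{\tau<\tau(y_i)\}\subset\Omega_i$. Indeed, a core point of this set lies in one of the balls. The descending ray from a collar point of this set leaves the collar at such a core point.

So $(y_i)$ is early and represents one of the sites $Y^l$. Its limit lies in $B(x^l,\rho-1)$, although $d(y_i,x_i^l)\ge\rho$. This contradiction proves Theorem \ref{T3}.\qed

\end{document}
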